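\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathscr H}}
\newcommand{\VV}{{\mathscr V}}
\newcommand{\Lo}{{\mathscr L_1}}
\newcommand{\dd}{{\mathfrak d}}
\newcommand{\bq}{{\mathbf q}}
\newcommand{\by}{{\mathbf y}}
\newcommand{\bU}{{\mathbf U}}
\newcommand{\Gq}{\Gamma_{\rm q}}
\newcommand{\Gc}{\Gamma_{\rm c}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}

\title{Lindblad evolution from a single chaotic degree of freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}

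\begin{document}

\begin{abstract}
We show that an environment consisting of one chaotic degree of freedom, which is never reset, produces Lindblad evolution for times polynomial in $1/h$, far past its own Ehrenfest time. The environment is a quantized Anosov map of the torus defined by a typical, $h$-independent potential. Combined with the classical--quantum correspondence for Lindblad evolution studied by Hern\'andez--Ranard--Riedel and Galkowski--Zworski, this gives classical behaviour on a polynomial time scale starting from unitary dynamics with only one additional degree of freedom. The same method shows that a kicked system with arbitrary dynamics has classical correlation functions for polynomial times once it is generically coupled to a sufficiently hyperbolic cat map.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intr}

If a system with Hilbert space $\HH$ is part of a closed system with Hilbert space $\HH_E\otimes\HH$, then its state $A(t)$ is the partial trace, $\tr_E$, of a density matrix which evolves unitarily. In general $A(t)$ satisfies no closed equation. It is customary to model it by the equation of Gorini--Kossakowski--Sudarshan \cite{gks} and Lindblad \cite{lin}, which for self-adjoint jump operators $L_j$ and a real symmetric matrix $D\geq0$ reads
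\begin{equation}
\label{eq:lind}
\partial_tA=\mathcal L_DA,\qquad \mathcal L_DA:=-i[H,A]-\tfrac12\sum_{j,k}D_{jk}[L_j,[L_k,A]].
\end{equation}
For semiclassical Hamiltonians, Hern\'andez--Ranard--Riedel \cite{hrr} and Galkowski--Zworski \cite{gz} proved that the last term, even when weak, keeps $A(t)$ close to the solution of a classical Fokker--Planck equation for times which are powers of $1/h$; see also Li \cite{li} and Smith \cite{smi}. Without that term, Egorov's theorem guarantees agreement with classical mechanics only up to the Ehrenfest time, which is of order $\log(1/h)$.

In those papers \eqref{eq:lind} is postulated. Its standard derivations use infinitely many degrees of freedom, either in a reservoir (Davies \cite{dav}) or as a supply of fresh auxiliary systems (Attal--Pautrat \cite{ap}). It has long been argued, on numerical and heuristic grounds, that a few chaotic degrees of freedom should do just as well: see Adachi--Toda--Ikeda \cite{ati}, Kolovsky \cite{kol}, Rossini--Benenti--Casati \cite{rbc} and the review \cite{jp}. The question of how a closed system decoheres itself was taken up recently by Pilatowsky-Cameo--Cotler--Ranard--Riedel \cite{pcrr}, who obtain \eqref{eq:lind} for a many-body spin model by a heuristic argument supported by numerics.

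The difficulty with a small environment is that it has an Ehrenfest time of its own. To use its classical chaos for longer than $\log(1/h)$ one seems to need another environment. In this paper we prove that, typically, one does not.

\subsection{Assumptions on the environment}
Let $\TT^d=\RR^d/\ZZ^d$ and $e(x):=e^{2\pi ix}$. We fix a symmetric $d\times d$ matrix $\Omega$ with even integer entries, and for $V\in C^5(\TT^d;\RR)$ we put
\[
\Phi(q):=\tfrac12\langle\Omega q,q\rangle+V(q),\qquad G:=\nabla\Phi:\TT^d\to\TT^d .
\]
The classical dynamics is given by the symplectic map of $\TT^{2d}$,
\begin{equation}
\label{eq:kappa}
\kappa_V(q_{m-1},q_m)=(q_m,q_{m+1}),\qquad q_{m+1}=G(q_m)-q_{m-1}.
\end{equation}
Its quantization, with Planck constant $(2\pi N)^{-1}$, acts on $\HH_E=\ell^2(\TT_N^d)$, where $\TT_N:=N^{-1}\ZZ/\ZZ$:
\[
U_V:=\mathcal F\,e(N\Phi),\qquad \mathcal Fu(q'):=N^{-\frac d2}\sum_{q\in\TT_N^d}e(-N\langle q,q'\rangle)u(q).
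\]
We assume hyperbolicity in the first variable only:
\begin{equation}
\label{eq:hyp}
\partial_1^2\Phi\geq4+\sum_{(i,j)\neq(1,1)}|\partial_i\partial_j\Phi| .
\end{equation}
For $d=1$ this says that $\Omega+V''\geq4$, and $\kappa_V$ is then an Anosov map. We write $\VV$ for the set of $V\in C^5$ satisfying \eqref{eq:hyp}, and $\VV_K:=\{V\in\VV:\|V\|_{C^5}\leq K\}$.

The symbol $\PP$ and the words ``almost every $V$'' refer to the law of
\begin{equation}
\label{eq:V}
V=V_0+\varepsilon\sum_{k\in\ZZ^d}\langle k\rangle^{-s}\omega_k\big(\cos2\pi\langle k,q\rangle+\sin2\pi\langle k,q\rangle\big).
\end{equation}
Here the $\omega_k$ are independent standard Gaussians, while $V_0\in C^\infty(\TT^d;\RR)$, $\varepsilon>0$ and the integer $s\geq d+6$ are arbitrary. Almost surely $V\in C^{s-d-1}$. If $V_0$ satisfies \eqref{eq:hyp} strictly, then $\PP(\VV)\to1$ as $\varepsilon\to0$. We stress that $V$ depends neither on time nor on $N$. Throughout the paper
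\[
\delta:=\frac1{1600\,s}.
\]

\subsection{Lindblad evolution of finite dimensional systems}
Let $d=1$, fix $n\geq1$ and put $f_{2j-1}(q):=\sqrt2\cos2\pi jq$, $f_{2j}(q):=\sqrt2\sin2\pi jq$, $1\leq j\leq n$. We couple the environment to a system with Hamiltonian $H$ through self-adjoint operators $L_1,\dots,L_{2n}$. As in \cite{rbc} the coupling is kicked, and the evolution over one period $\tau$ is
\begin{equation}
\label{eq:model}
\bU:=\big(U_V\otimes e^{-i\tau H}\big)\exp\Big(-i\sqrt\tau\sum_{j=1}^{2n}f_j\otimes L_j\Big),\qquad \tau:=N^{-5\delta}.
\end{equation}
If the environment starts at infinite temperature and the system starts with density matrix $A$, the state of the system at time $t=m\tau$ is
\begin{equation}
\label{eq:AN}
A_N(t):=\tr_E\,\bU^m\big(N^{-1}I\otimes A\big)\bU^{-m}.
\end{equation}
We compare it with the evolution by $\mathcal L:=\mathcal L_{D_V}$, where $D_V$ is the Green--Kubo matrix of \eqref{eq:kappa}:
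\begin{equation}
\label{eq:GK}
(D_V)_{jk}:=\sum_{m\in\ZZ}\int_{\TT^2}f_j(q_m)f_k(q_0)\,dq_{-1}dq_0 .
\end{equation}

\begin{theo}
\label{t:1}
For almost every $V\in\VV$ there is $N_0$ such that the following holds for $N\geq N_0$. If $\dim\HH\leq N^\delta$, $\|H\|\leq1$, $\|L_j\|\leq1$, and $A$ is any density matrix, then in the trace norm
\begin{equation}
\label{eq:t1}
\|A_N(t)-e^{t\mathcal L}A\|_\Lo\leq N^{-\delta},\qquad t\in\tau\NN,\quad t\leq N^\delta .
\end{equation}
\end{theo}

\noindent
{\bf Remarks.} 1. In \eqref{eq:t1} the environment makes up to $N^{6\delta}$ steps. Egorov's theorem covers $\mathcal O(\log N)$ of them.

\noindent
2. One potential works for all systems at once. Since $D_V>0$ for $\Omega\geq2n+4$ (Lemma \ref{l:GK}), it produces every Lindbladian with $2n$ self-adjoint jump operators, after a change of the unit of time. By enlarging $\HH$ we get \eqref{eq:t1} in the diamond norm when $\dim\HH\leq N^{\delta/2}$.

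\subsection{Lindblad evolution of semiclassical systems}
We now let $\HH=L^2(\RR^n)$ and, in the scaling of \cite{gz,hrr},
\begin{equation}
\label{eq:semi}
\begin{gathered}
H=h^{-1}p^{\rm w}(x,hD_x),\qquad L_j=(\gamma/h)^{\frac12}Z_j,\qquad Z:=(x,hD_x),\\
p(z)=p_2(z)+\int_{\RR^{2n}}e^{i\langle k,z\rangle}d\mu(k)\in\RR,\qquad z=(x,\xi).
\end{gathered}
\end{equation}
Here $p_2\geq0$ is a quadratic form and $\mu$ is a complex measure with all moments finite. This includes Schr\"odinger operators with smooth periodic potentials, as well as the chaotic example in \cite[\S1.2]{gz}. Nothing is assumed about the dynamics of $p$. The initial state is a mixture of coherent states,
\begin{equation}
\label{eq:coh}
A=\int\psi_{z}\langle\bullet,\psi_{z}\rangle\,d\lambda(z),\qquad \psi_{(x_0,\xi_0)}(x)=(\pi h)^{-\frac n4}e^{-(x-x_0)^2/2h+i\langle x,\xi_0\rangle/h},
\end{equation}
where $\lambda$ is any probability measure on a fixed bounded set.

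\begin{theo}
\label{t:2}
Suppose that $d=1$, $\Omega\geq2n+4$, and that \eqref{eq:semi} and \eqref{eq:coh} hold. For every $K$ there is $C$ such that for $(2\pi N)^{-1}\leq h\leq1$, $0<\gamma\leq1$ and any bounded operator $B$,
\begin{equation}
\label{eq:t2}
\big|\tr B\big(A_N(t)-e^{t\mathcal L}A\big)\big|\leq N^{-\delta}\|B\|,\qquad t\in\tau\NN,\quad t\leq N^\delta,
\end{equation}
for all $V\in\VV_K$ outside a set of probability at most $CN^{-\delta}$.
\end{theo}

\noindent
{\bf Remarks.} 1. Suppose that the system and the environment have the same Planck constant, $h=(2\pi N)^{-1}$, and let $a(t)$ solve
\[
\partial_ta=-H_pa+\tfrac12\gamma h\sum_{j,k}(D_V)_{jk}H_{z_j}H_{z_k}a,\qquad a(0)^{\rm w}=A,
\]
where $H_p$ and $H_{z_j}$ are Hamiltonian vector fields. By \cite[Theorem 1.1]{hrr}, the expectations of an observable $b$ in $e^{t\mathcal L}A$ and in $a(t)$ differ by at most $Ct\gamma^{-3/2}h^{1/2}(\|b^{\rm w}\|+\|b\|_{L^\infty})$. Hence \eqref{eq:t2} gives
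\[
\Big|\tr\big(A_N(t)b^{\rm w}\big)-(2\pi h)^{-n}\!\int a(t)\,b\,dz\Big|\leq C\big(h^\delta+t\gamma^{-\frac32}h^{\frac12}\big)\big(\|b^{\rm w}\|+\|b\|_{L^\infty}\big).
\]
Thus one extra degree of freedom makes the system classical for polynomial times whenever $\gamma=h^\beta$ with $0\leq\beta<\frac13$. The exponent $\frac13$ is the threshold found in \cite{gz,hrr}.

\noindent
2. The exceptional set depends on the system and on $B$. A trace norm estimate cannot be expected when $N\sim1/h$ and $n$ is large, as the rank of $A_N(t)$ is at most $N^2$ for a pure initial state. For any sequence of data indexed by $N$, and almost every $V\in\VV$, \eqref{eq:t2} holds for a set of $N$ of density one. Indeed, the sum of $1/N$ over the remaining $N$ has finite expectation on $\VV_K$.

\noindent
3. The environment does not need any initial entropy. If it starts in a pure state $u$, then $\tr BA_N(t)$ is replaced by $\langle Xu,u\rangle$ with $\|X\|\leq\|B\|$. For $u$ uniformly distributed on the unit sphere this has mean $\tr BA_N(t)$ and variance at most $\|B\|^2/N$.

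\subsection{Closed systems with $h$-independent coupling}
The same method applies when the system is itself a kicked map and the coupling is a part of $V$. For $b=\sum\hat b(k,l)e(\langle k,q_{-1}\rangle+\langle l,q_0\rangle)$ the Weyl quantization is
\[
\Op(b)u(q):=\sum_{k,l\in\ZZ^d}\hat b(k,l)\,e\big(\langle l,q-\tfrac k{2N}\rangle\big)\,u\big(q-\tfrac kN\big).
\]
The following is a consequence of the general Theorem \ref{t:4} in \S\ref{s:agree}.

\begin{theo}
\label{t:3}
Let $d\geq1$. For almost every $V\in\VV$ there is $N_0$ such that for $N\geq N_0$, $1\leq m\leq N^\delta$ and all $a,b\in C^\infty(\TT^{2d})$,
\begin{equation}
\label{eq:t3}
\Big|N^{-d}\tr\big(U_V^{-m}\Op(b)U_V^m\Op(a)\big)-\int_{\TT^{2d}}(b\circ\kappa_V^m)\,a\Big|\leq N^{-\delta}\|a\|_{C^{2d+2}}\|b\|_{C^{2d+2}} .
\end{equation}
\end{theo}

\noindent
{\bf Example.} Take $d=2$, $\Omega={\rm diag}(\Omega_1,2)$ and $V_0=(2\pi)^{-2}\lambda\cos2\pi q^{(2)}$, where $\lambda\in\RR$ and $\Omega_1>6+|\lambda|$. Then $\kappa_V$ is Chirikov's standard map, with any value of its parameter, coupled to a cat map with an arbitrarily small strength $\varepsilon$. The restoration of classical behaviour by a weak coupling of this type was observed numerically, for kicked rotors, in \cite{ati}.

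\noindent
{\bf Remarks.} 1. Some potentials have to be excluded. For $d=1$ and $V=0$ there are infinitely many $N$ for which $U_0^m$ is a scalar at some $m\sim\log N$ \cite{bdb}, and \eqref{eq:t3} then fails.

\noindent
2. The proof gives no explicit $V$, and it does not reach polynomial times for $V\in C^\infty$, since $\delta\to0$ as $s\to\infty$. An environment at infinite temperature produces no friction. We have not tried to optimize $\delta$.

\medskip

The proofs rest on the fact that a typical potential contains its own noise. The law of $V$ hardly changes if on each cube of a fine grid we add a tiny random affine function. The constant terms become independent phases, which record the set of cubes visited. A path which follows \eqref{eq:kappa} and does not return near itself is determined by that unordered set. Distinct paths of this kind are therefore \emph{exactly} orthogonal, however many of them there are. Along such a path each random slope is met only once, so it acts as fresh noise. We are then dealing with an open system, for which, as in \cite{gz,hrr}, errors add up instead of multiplying.

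That random phases keep a record of the points at which they are applied is the idea behind Zhandry's technique \cite{zha} in quantum cryptography. Treating a frozen field as fresh noise along a self-avoiding trajectory goes back to Kesten--Papanicolaou \cite{kp}. In quantum chaos, $h$-dependent random perturbations have been used on logarithmic time scales by Eswarathasan--Rivi\`ere \cite{er}, Ingremeau--Vogel \cite{iv} and Moy \cite{moy}.

Apart from standard tools of probability and semigroup theory, we use only the facts about Anosov maps recalled in \S\ref{s:mix}. In \S\ref{s:wave} we show that repeated measurements of position turn the quantum map into a Markov chain. In \S\ref{s:cla} we estimate recurrence and mixing for the classical map with noise. The main step is in \S\ref{s:frozen}, where the noise is extracted from the potential. The general result on agreement of quantum and classical dynamics follows in \S\ref{s:agree}, and Theorems \ref{t:1} and \ref{t:2} are proved in \S\ref{s:lind}. Appendix \ref{a:app} contains the trace class estimates for the unbounded operators \eqref{eq:semi}.

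\section{Wave packets and measurements}
\label{s:wave}

We first fix some conventions. On $\RR^d$ and $\TT^d$, $|\bullet|$ is the $\ell^\infty$ distance to $0$. We fix $K$ and denote by $\VV_K^+$ the set of $V$ with $\|V\|_{C^5}\leq K+1$ which satisfy \eqref{eq:hyp} with $4$ replaced by $3$. Unless stated otherwise,
\[
V\in\VV_K^+,\qquad 1\leq T\leq N^{6\delta}.
\]
Constants depend only on $d,n,s,\varepsilon,\Omega,K$, and in Theorem \ref{t:2} also on $p$ and on the bounded set in \eqref{eq:coh}. We always take $N$ large in terms of the same data. We write $\rho(u):=u\langle\bullet,u\rangle$ and note that
\begin{equation}
\label{eq:rho}
\sum_i\|\rho(u_i)-\rho(v_i)\|_\Lo\leq2\Big(\sum_i\|u_i-v_i\|^2\Big)^{\frac12}\quad\text{if }\ \sum_i\|u_i\|^2\leq1,\ \ \sum_i\|v_i\|^2\leq1 .
\end{equation}
The same holds with expectations in place of sums.

Choose an even function $0\not\equiv g\in C_{\rm c}^\infty((-1,1)^d;[0,\infty))$ and put
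\[
\ell:=N^{\frac14},\qquad g_k:=c_\ell\,g(k/\ell),\qquad \hat g(\eta):=\sum_{k\in\ZZ^d}g_ke(-\langle k,\eta\rangle),\qquad \nu:=|\hat g|^2,
\]
where $c_\ell>0$ is fixed by $\sum g_k^2=1$. Then $\nu$ is an even probability density on $\TT^d$, and
\begin{equation}
\label{eq:nu}
\int e(\langle l,\eta\rangle)\nu\,d\eta=\sum_kg_kg_{k+l}\in[0,1],\qquad\int|\eta|^2\nu\,d\eta\leq C\ell^{-2},\qquad\|\nu\|_{C^j}\leq C_j\ell^{d+j}.
\end{equation}
The second bound follows from Parseval's identity applied to first differences of $g_k$. The $k$'s with $g_k\neq0$ are distinct modulo $N$. Hence Parseval's identity on $\TT_N^d$ gives, for all $u,v\in\TT^d$,
\begin{equation}
\label{eq:pars}
N^{-d}\sum_{y\in\TT_N^d}\nu(y+u)=1,\qquad N^{-d}\sum_{y\in\TT_N^d}|\hat g(y+u+v)-\hat g(y+u)|^2\leq C\ell^2|v|^2 .
\end{equation}

For $y\in\TT_N^d$ and $x\in\TT^d$ we define functions on $\TT_N^d$, supported in $\{y+k/N:|k|<\ell\}$, by
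\[
M_y(y+k/N):=g_k,\qquad\varphi_{x,y}(y+k/N):=g_ke(-\langle x,k\rangle).
\]
We regard $M_y$ as a multiplication operator, describing a measurement of position with outcome $y$. The unit vector $\varphi_{x,y}$ is a wave packet at $(q_{-1},q_0)=(x,y)$. Directly from the definitions,
\begin{equation}
\label{eq:res}
\sum_{y\in\TT_N^d}M_y^2=I,\qquad N^{-d}\sum_{x,y\in\TT_N^d}\rho(\varphi_{x,y})=I .
\end{equation}
One step of the dynamics followed by a measurement produces wave packets of the original shape:

\begin{lemm}
\label{l:step}
Let $S(q)$, $q\in\TT_N^d$, be unitary operators on $\HH$, and let $\psi$ be a unit vector with $\|(S(q)-S(q'))\psi\|\leq N^{\frac12}|q-q'|$. Let $S$ act on $\HH_E\otimes\HH=\ell^2(\TT_N^d;\HH)$ by multiplication. Then for $x,y\in\TT_N^d$ there are numbers $\alpha_{y'}$ such that $|\alpha_{y'}|^2=N^{-d}\nu(y'+x-G(y))$ and
\[
\sum_{y'\in\TT_N^d}\big\|M_{y'}U_VS(\varphi_{x,y}\otimes\psi)-\alpha_{y'}\,\varphi_{y,y'}\otimes S(y)\psi\big\|^2\leq CN^{-\frac12}.
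\]
\end{lemm}

\begin{proof}
For $q=y+k/N$ with $|k|<\ell$ we have $\|(S(q)-S(y))\psi\|\leq N^{-\frac14}$ and $N\Phi(q)=N\Phi(y)+\langle G(y),k\rangle+\mathcal O(N^{-\frac12})$. Hence, with $x':=x-G(y)$,
\[
U_VS(\varphi_{x,y}\otimes\psi)=e(N\Phi(y))\,\mathcal F\varphi_{x',y}\otimes S(y)\psi+\mathcal O(N^{-\frac14}).
\]
By \eqref{eq:res} the map $u\mapsto(M_{y'}u)_{y'}$ is an isometry, so this error is acceptable. We have $\mathcal F\varphi_{x',y}(q')=N^{-\frac d2}e(-N\langle y,q'\rangle)\hat g(q'+x')$, and therefore
\[
(M_{y'}\mathcal F\varphi_{x',y})(y'+l/N)=N^{-\frac d2}e(-N\langle y,y'\rangle)\,\hat g(y'+x'+l/N)\,\varphi_{y,y'}(y'+l/N).
\]
It remains to drop $l/N$ from the argument of $\hat g$. By \eqref{eq:pars}, the sum over $y'$ of the squared norms of the resulting errors is at most $C\sum_lg_l^2\ell^2|l/N|^2\leq CN^{-1}$.
\end{proof}

We now describe the systems to which this can be applied repeatedly. A \emph{probe of length $T$} consists of a density matrix $A$ on a separable Hilbert space $\HH$, and of unitary operators $S_m(q)$, $q\in\TT^d$, $0\leq m<T$, satisfying the Hilbert--Schmidt bound
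\begin{equation}
\label{eq:probe}
\big\|(S_m(q)-S_m(q'))S_{m-1}(q_{m-1})\cdots S_0(q_0)A^{\frac12}\big\|_{\mathscr L_2}\leq N^{\frac12}|q-q'|
\end{equation}
for all $m$ and all $q,q',q_0,\dots,q_{m-1}$. If the probe is driven by a sequence $\bq=(q_m)$, its final state is
\[
A(\bq):=S_\bq AS_\bq^*,\qquad S_\bq:=S_{T-1}(q_{T-1})\cdots S_0(q_0).
\]
Changing one $q_m$ at a time we see that
\begin{equation}
\label{eq:lip}
\|A(\bq)-A(\bq')\|_\Lo\leq2TN^{\frac12}\max_m|q_m-q_m'| .
\end{equation}
If the probe is driven by the quantum map, its final state is
\begin{equation}
\label{eq:Gq}
\Gq(V):=N^{-d}\tr_E\,\bU_V(I\otimes A)\bU_V^*,\qquad \bU_V:=U_VS_{T-1}\cdots U_VS_0 .
\end{equation}

\begin{lemm}
\label{l:chain}
Suppose that $A=\rho(\psi)$. For lattice points $z=(y_{-2},y_{-1})$ and $\by=(y_0,\dots,y_T)$ put
\begin{gather*}
\Xi_{z,\by}:=M_{y_T}U_VS_{T-1}M_{y_{T-1}}\cdots U_VS_0M_{y_0}(U_V\varphi_z\otimes\psi),\\
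p_z(\by):=\prod_{m=0}^TN^{-d}\nu\big(y_m+y_{m-2}-G(y_{m-1})\big).
\end{gather*}
Then $\sum_\by\|\Xi_{z,\by}\|^2=\sum_\by p_z(\by)=1$, and
\[
\sum_\by\big\|\tr_E\rho(\Xi_{z,\by})-p_z(\by)A(\by)\big\|_\Lo\leq CTN^{-\frac14}.
\]
\end{lemm}

\begin{proof}
The normalizations come from \eqref{eq:res} and \eqref{eq:pars}. We apply Lemma \ref{l:step} first with $S=I$ and then with $S=S_0,\dots,S_{T-1}$, which is allowed by \eqref{eq:probe}. The maps $u\mapsto(M_yU_VS_mu)_y$ are isometries, so the errors add up:
\[
\Big(\sum_\by\|\Xi_{z,\by}-\alpha_\by\,\varphi_{y_{T-1},y_T}\otimes S_\by\psi\|^2\Big)^{\frac12}\leq CTN^{-\frac14},\qquad|\alpha_\by|^2=p_z(\by).
\]
The estimate now follows from \eqref{eq:rho}.
\end{proof}

\section{The classical dynamics with noise}
\label{s:cla}

The \emph{noisy orbit} is the random sequence defined by
\begin{equation}
\label{eq:noisy}
q_{m+1}=G(q_m)-q_{m-1}+\eta_m,\qquad m\geq-1,
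\end{equation}
where $(q_{-2},q_{-1})$ is uniformly distributed, the $\eta_m$ have density $\nu$, and all of these are independent. For fixed noise each step preserves volume. Hence each pair $(q_{m-1},q_m)$ is uniformly distributed and independent of the noise.

\subsection{Recurrence}
The next lemma is the only place where hyperbolicity enters the proofs of Theorems \ref{t:3} and \ref{t:4}.

\begin{lemm}
\label{l:rec}
For $m\neq m'$ and $r>0$, the probability that $|q_m-q_{m'}|\leq r$ is at most $Cr$.
\end{lemm}

\begin{proof}
By stationarity we may take $m'=-1$ and $m\geq0$. We lift \eqref{eq:noisy} to $\RR^d$ and denote the first coordinate of $q_m$ by $\zeta_m$. We fix the noise, $q_{-1}$, and all coordinates of $q_0$ except $\zeta_0$.

We claim that $\zeta_m$ is an increasing function of $\zeta_0$, and that $(u,v):=(q_{m-1}',q_m')$ satisfies
\begin{equation}
\label{eq:cone}
|u|,|v|\leq1,\qquad|u'|,|v'|\leq C_0,
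\end{equation}
where primes denote $d/d\zeta_m$. This is clear for $m=0$. Assume it for $m$, and put
\[
w:=q_{m+1}'=\nabla^2\Phi(q_m)v-u,\qquad\beta:=1+\sum_{i\neq1}\sum_j|\partial_i\partial_j\Phi(q_m)| .
\]
We have $v_1=1$, $v_1'=0$ and $V\in\VV_K^+$, and the Hessian is symmetric. It follows that
\[
w_1\geq\beta+1\geq2,\qquad|w_i|\leq\beta\ \text{ for }i\neq1,\qquad|w'|\leq C_1+\beta C_0,
\]
with $C_1$ independent of $C_0$. In particular $d\zeta_{m+1}/d\zeta_m=w_1\geq2$. The pair $(u,v)$ at time $m+1$ is $(v,w)/w_1$. One of its entries is identically $1$. The others are at most $1$ in absolute value, and their derivatives with respect to $\zeta_{m+1}$ are bounded by
\[
2(C_1+\beta C_0)(\beta+1)^{-2}\leq\tfrac12(C_1+C_0).
\]
This proves \eqref{eq:cone} with $C_0=C_1$.

The bounds on $w_1$ and $w_1'$ show that $\log(d\zeta_m/d\zeta_0)$ has derivative at most $C\sum_{i\geq1}2^{-i}$ with respect to $\zeta_m$. So if $\zeta_0$ is uniform on $[0,1]$, then $\zeta_m$ ranges over an interval of length at least $1$, and the logarithm of its density is uniformly Lipschitz there. Hence $\zeta_m$ modulo $1$ has density bounded by $C$. As $q_{-1}$ was fixed, the lemma follows.
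\end{proof}

The chain in Lemma \ref{l:chain} is a discretization of \eqref{eq:noisy}. We write $\lfloor q\rfloor$ for the point of $\TT_N^d$ obtained by rounding down each coordinate of $q$.

\begin{lemm}
\label{l:couple}
Let $z=(y_{-2},y_{-1})$ be uniform on $\TT_N^{2d}$ and let $\by$ have law $p_z$. This sequence can be coupled with the noisy orbit so that $y_m=\lfloor q_m\rfloor$ for all $-2\leq m\leq T$, except with probability $CT\ell/N$.
\end{lemm}

\begin{proof}
We put $z=(\lfloor q_{-2}\rfloor,\lfloor q_{-1}\rfloor)$. Suppose that the sequences agree up to time $m$. The conditional probability that $\lfloor q_{m+1}\rfloor=y$ is then an average of $N^{-d}\nu(y+y_{m-1}-G(y_m)+v)$ over shifts $|v|\leq C/N$, with weights independent of $y$. By \eqref{eq:pars} and the Cauchy--Schwarz inequality, this law is within $C\ell/N$ of the conditional law of $y_{m+1}$ in total variation. We use a maximal coupling at each step.
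\end{proof}

\subsection{Mixing}
\label{s:mix}
In this subsection $d=1$. If $V\in C^4$ and $\Phi''\geq3$, then $\kappa_V$ is an area preserving $C^3$ Anosov diffeomorphism. Such a map has a $C^3$ neighbourhood in which all area preserving maps mix $C^2$ functions exponentially, with the same constants. This follows from the spectral gap and spectral stability theorems of Gou\"ezel--Liverani \cite[\S2]{gl}. Since $\VV_K^+$ is relatively compact in $C^4$, there is $\theta<1$ such that on its closure
\begin{equation}
\label{eq:mix}
\Big|\int(u\circ\kappa_V^m)\,v-\int u\int v\Big|\leq C\theta^{|m|}\|u\|_{C^2}\|v\|_{C^2},\qquad m\in\ZZ .
\end{equation}
We also use the fact that a smooth function with mean zero and asymptotic variance zero sums to zero along every periodic orbit. This is \cite[Proposition 4.12]{pp} applied to a Markov coding of $\kappa_V$.

\begin{lemm}
\label{l:GK}
On $\VV_K$ we have $0\leq D_V\leq C$. If $\Omega\geq2n+4$, then also $D_V\geq1/C$.
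\end{lemm}

\begin{proof}
By \eqref{eq:mix} the series \eqref{eq:GK} converges uniformly, so $D_V$ is continuous on the compact closure of $\VV_K$ in $C^4$. Moreover, $\langle D_Vv,v\rangle$ is the asymptotic variance of $f=\sum v_jf_j$. If it vanishes, then $f(q)=0$ for every fixed point $(q,q)$ of $\kappa_V$, that is, whenever $G(q)-2q\in\ZZ$. The map $q\mapsto G(q)-2q$ has degree $\Omega-2$, so there are more than $2n$ such points. Since $f$ is a trigonometric polynomial of degree at most $n$, we get $v=0$.
\end{proof}

The density of $(q_{m-1},q_m)$ under \eqref{eq:noisy} evolves by the operator
\begin{equation}
\label{eq:P}
\mathcal Pu(x,y):=\int u(x',x)\,\nu(x'+y-G(x))\,dx' .
\end{equation}
The proof of the next lemma follows the method of Feng--Iyer \cite{fi}.

\begin{lemm}
\label{l:gap}
If $\int u=0$, then $\|\mathcal P^mu\|_{L^2}\leq2\exp\big(-m/(C\log^2N)\big)\|u\|_{L^2}$.
\end{lemm}

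\begin{proof}
We have $\mathcal P=\mathcal N\mathcal K$, where $\mathcal Ku=u\circ\kappa_V^{-1}$ is unitary and $\mathcal N$ is convolution with $\nu$ in $y$. By \eqref{eq:nu}, $0\leq\mathcal N\leq1$, and hence $\|v-\mathcal Nv\|^2\leq\|v\|^2-\|\mathcal Nv\|^2$. The kernel of $\mathcal P^2$ is $\nu(x''+x-G(x'))\nu(x'+y-G(x))$, so \eqref{eq:nu} also gives $\|\mathcal P^2\|_{L^2\to C^2}\leq C\ell^4=CN$.

Let $\|u\|=1$, $u_m:=\mathcal P^mu$ and $\epsilon:=1-\|u_{m_0+2}\|^2$, where $m_0=\lceil C\log N\rceil$. If $C$ is large, \eqref{eq:mix} shows that $|\langle\mathcal K^{m_0}u_2,u_{m_0+2}\rangle|\leq\frac12$. On the other hand,
\[
\|u_{m_0+2}-\mathcal K^{m_0}u_2\|\leq\sum_{m=2}^{m_0+1}\big(\|u_m\|^2-\|u_{m+1}\|^2\big)^{\frac12}\leq(m_0\epsilon)^{\frac12}.
\]
Thus $1-\epsilon\leq\frac12+(m_0\epsilon)^{\frac12}$, which gives $\epsilon\geq1/(16m_0)$. The lemma follows by iteration.
\end{proof}

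\section{Frozen noise}
\label{s:frozen}

We divide $\TT^d$ into cubes of side $r$, where $1/r$ is the integer part of $N^{100\delta}=N^{1/(16s)}$. We identify each cube with its centre $c$. The \emph{core} of $c$ is the concentric cube of side $r-r^2$, and $\Pi_c$ denotes multiplication by its indicator function. Choose $\chi_c\in C^\infty$ supported in the interior of the cube, equal to $1$ on the core, and satisfying $|\partial^\alpha\chi_c|\leq C_\alpha r^{-2|\alpha|}$. We define the random potential
\begin{equation}
\label{eq:W}
W(q):=\sum_c\chi_c(q)\big(N^{-1}\theta_c+\langle\eta_c,q-c\rangle\big).
\end{equation}
Here $\theta_c$ is uniform on $[0,1]$, $\eta_c\in[-\frac12,\frac12)^d$ has density $\nu$, and all these variables are independent. We write $\PP_W$ and $\EE_W$ for the corresponding probability and expectation.

The potential $W$ depends on $N$ and is only a tool. The following lemma turns statements about $V+W$ into statements about $V$.

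\begin{lemm}
\label{l:transfer}
Suppose that $\mathscr B\subset\VV_K$ is a Borel set and that $\PP_W(V+W\in\mathscr B)\leq\epsilon$ for every $V\in\VV_K^+$. Then $\PP(\mathscr B)\leq3\sqrt\epsilon$.
\end{lemm}

\begin{proof}
The Cameron--Martin norm of \eqref{eq:V} is $\|W\|_*:=\varepsilon^{-1}\|W\|_{H^s}$. By \eqref{eq:nu},
\[
\EE_W\|W\|_*^2\leq Cr^{-4s}\ell^{-2}\leq CN^{-\frac14}.
\]
By Sobolev embedding, the event $\{\|W\|_*\leq1,\ \|W\|_{C^5}\leq d^{-2}\}$ then has probability at least $\frac12$. On that event, $V+W\in\VV_K$ implies $V\in\VV_K^+$. By Fubini's theorem it contains some $W$ with $\PP(\mathscr B-W)\leq2\epsilon$. The Cameron--Martin theorem says that the translate of $\PP$ by $-W$ has a density of norm $\exp(\frac12\|W\|_*^2)$ in $L^2(\PP)$. Hence $\PP(\mathscr B)\leq e^{\frac12}(2\epsilon)^{\frac12}$.
\end{proof}

From now on $V\in\VV_K^+$ is fixed. We will use McDiarmid's inequality \cite{mcd}: if a real function $X(W)$ changes by at most $\Delta$ when a single pair $(\theta_c,\eta_c)$ is changed, then
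\begin{equation}
\label{eq:mcd}
\PP_W(|X-\EE_WX|>a)\leq2\exp(-2a^2r^d/\Delta^2).
\end{equation}
We first show that the orbits of $\kappa_{V+W}$ are distributed like the noisy orbit.

\begin{lemm}
\label{l:class}
Let $F(q_0,\dots,q_{T-1})$ be a measurable function with $|F|\leq2$. Let $X(W)$ be the integral over $(q_{-1},q_0)\in\TT^{2d}$ of $F$ evaluated on the orbit of $\kappa_{V+W}$, and let $\EE F$ be its expectation on the noisy orbit. Then
\[
\PP_W\big(|X(W)-\EE F|>N^{-28\delta}\big)\leq\exp(-N^{26\delta}).
\]
\end{lemm}

\begin{proof}
On the core of $c$ we have $\nabla W=\eta_c$, and $\eta_c$ has no influence on an orbit before its first visit to $c$. So for random $W$ and a uniform initial point, the orbit of $\kappa_{V+W}$ and the noisy orbit have the same law on the event that $q_0,\dots,q_{T-1}$ lie in the cores of distinct cubes. The complement of the cores has volume at most $dr$. By Lemma \ref{l:rec} the event therefore fails with probability at most $CT^2r$. Hence $|\EE_WX-\EE F|\leq CN^{-88\delta}$.

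Changing $\eta_c$ affects only the orbits which visit $c$ before time $T$. As $\kappa_{V+W}$ preserves volume, their initial points have measure at most $Tr^d$. We apply \eqref{eq:mcd} to the real and imaginary parts of $X$, with $\Delta=4Tr^d$ and $a=N^{-30\delta}$.
\end{proof}

We now come to the quantum counterpart of this, which is the main step of the paper. For a probe we denote by
\[
\Gamma_\nu:=\EE A(\bq)
\]
its average final state when it is driven by the noisy orbit \eqref{eq:noisy}.

\begin{prop}
\label{p:main}
For any probe of length $T\leq N^{6\delta}$, and for $J=1,2$,
\[
\big\|\EE_W\,\Gq(V+W)^{\otimes J}-\Gamma_\nu^{\otimes J}\big\|_\Lo\leq C(T^3r)^{\frac12}\leq N^{-40\delta}.
\]
\end{prop}

\begin{proof}
We may assume that $A=\rho(\psi)$. Indeed, we can replace $\HH$ by $\mathscr L_2(\HH)\simeq\HH\otimes\overline\HH$ and take $\psi=A^{\frac12}$, since partial traces do not increase the trace norm.

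We work with $J$ copies of $\HH_E\otimes\HH$, all evolving with the same $W$. Fix $z=(z^1,\dots,z^J)$ with $z^j\in\TT_N^{2d}$, and put
\[
\Psi_0:=\bigotimes_{j=1}^J(U_V\varphi_{z^j}\otimes\psi),\qquad\bU_m:=(U_{V+W}S_m)^{\otimes J},\qquad\Psi_T:=\bU_{T-1}\cdots\bU_0\Psi_0 .
\]
The vector $\Psi_0$ does not depend on $W$. By \eqref{eq:res}, $\Gq(V+W)^{\otimes J}$ is the average of $\tr_E\rho(\Psi_T)$ over $z$.

\smallskip\noindent
\emph{Step 1: orthogonality of histories.} A \emph{history} of length $m$ is an array of cubes $\alpha=(c_i^j)$, $0\leq i<m$, $1\leq j\leq J$. We put $(c_{-2}^j,c_{-1}^j):=z^j$ and $C_0:=3+{\rm Lip}(G)$. We call $\alpha$ \emph{good} if its $Jm$ centres are at mutual distances greater than $2C_0r$ and
\begin{equation}
\label{eq:good}
|c_i^j+c_{i-2}^j-G(c_{i-1}^j)|\leq C_0r\qquad\text{for all }0\leq i<m,\ 1\leq j\leq J .
\end{equation}
We denote the set of good histories of length $m$ by $\mathscr G_m$. Initial segments of a good history are good. Moreover, \emph{a good history is determined by the unordered set of its cubes}. Indeed, once the cubes up to time $i-1$ are known, $c_i^j$ is the only element of that set which satisfies \eqref{eq:good}.

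For $\alpha\in\mathscr G_m$ we put
\[
\Psi_\alpha:=\bU_{m-1}\Pi_{\alpha,m-1}\cdots\bU_0\Pi_{\alpha,0}\Psi_0,\qquad\Pi_{\alpha,i}:=\bigotimes_{j=1}^J\Pi_{c_i^j}.
\]
Functions of $q$ commute with $S_i$, so \eqref{eq:W} gives
\begin{equation}
\label{eq:phase}
U_{V+W}S_i\Pi_c=e(\theta_c)\,U_VS_i\,e(N\langle\eta_c,q-c\rangle)\,\Pi_c .
\end{equation}
Thus $\Psi_\alpha$ is the product of $e(\sum_{c\in\alpha}\theta_c)$ and a vector which does not depend on the $\theta$'s. Distinct good histories give distinct characters of $(\theta_c)$. Hence all cross terms between them vanish exactly upon taking $\EE_W$.

We now define
\[
\widetilde\Psi_m:=\sum_{\alpha\in\mathscr G_m}\Psi_\alpha,\qquad P_m:=\EE_W\|\widetilde\Psi_m\|^2=\sum_{\alpha\in\mathscr G_m}\EE_W\|\Psi_\alpha\|^2 ,
\]
with $\widetilde\Psi_0=\Psi_0$ and $P_0=1$. For $\alpha\in\mathscr G_m$ let $\Pi^\alpha$ be the sum of $\Pi_{\alpha',m}$ over all $\alpha'\in\mathscr G_{m+1}$ extending $\alpha$. This is an orthogonal projection which does not depend on $W$, and
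\[
\bU_m\widetilde\Psi_m-\widetilde\Psi_{m+1}=\bU_m\sum_{\alpha\in\mathscr G_m}(I-\Pi^\alpha)\Psi_\alpha .
\]
The operator $\bU_m$ is unitary for each $W$, and cross terms vanish. Therefore
\[
\EE_W\|\bU_m\widetilde\Psi_m-\widetilde\Psi_{m+1}\|^2=\sum_{\alpha\in\mathscr G_m}\EE_W\|(I-\Pi^\alpha)\Psi_\alpha\|^2=P_m-P_{m+1}.
\]
Summing these errors, using unitarity again and the Cauchy--Schwarz inequality, we obtain $\EE_W\|\Psi_T-\widetilde\Psi_T\|^2\leq T(1-P_T)$. By \eqref{eq:rho},
\begin{equation}
\label{eq:step1}
\|\EE_W\tr_E\rho(\Psi_T)-\Gamma_{\rm good}\|_\Lo\leq2\big(T(1-P_T)\big)^{\frac12},\qquad\Gamma_{\rm good}:=\sum_{\alpha\in\mathscr G_T}\EE_W\tr_E\rho(\Psi_\alpha).
\end{equation}

\smallskip\noindent
\emph{Step 2: the slopes act as measurements.} For $q,q'\in\TT_N^d$ in the core of $c$, \eqref{eq:nu} gives
\[
\EE_W\,e(N\langle\eta_c,q-q'\rangle)=\sum_yM_y(q)M_y(q').
\]
So on operators of the form $\Pi_cX\Pi_c$, conjugating by $e(N\langle\eta_c,q-c\rangle)$ and averaging over $\eta_c$ is the same as applying $\sum_yM_y\bullet M_y$.

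In a good history each cube occurs only once, so the averages over its $\eta_c$'s can be taken one at a time. By \eqref{eq:res}, a final measurement does not change the partial trace. Hence \eqref{eq:phase} gives
\begin{equation}
\label{eq:sum}
\Gamma_{\rm good}=\sum_{\alpha\in\mathscr G_T}\ \sum_{\by=(\by^1,\dots,\by^J)}\tr_E\rho(\Xi_\by^\alpha).
\end{equation}
Here, in the notation of Lemma \ref{l:chain}, $\Xi_\by^\alpha$ is obtained from $\Xi_\by:=\bigotimes_j\Xi_{z^j,\by^j}$ by replacing $M_{y_i^j}$ with $M_{y_i^j}\Pi_{c_i^j}$ for all $j$ and all $i<T$.

We call $\by$ \emph{regular} if each $M_{y_i^j}$, $i<T$, is supported in the core of some cube $c_i^j$, and these cubes form a good history $\alpha$. In that case $\Xi_\by^\alpha=\Xi_\by$. Put
\[
\Gamma_{\rm all}:=\sum_\by\tr_E\rho(\Xi_\by),\qquad\Gamma_{\rm reg}:=\sum_{\by\text{ regular}}\tr_E\rho(\Xi_\by),\qquad\epsilon(z):=1-\tr\Gamma_{\rm reg}.
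\]
All the terms in \eqref{eq:sum} are positive operators. Thus $\Gamma_{\rm good}$ and $\Gamma_{\rm all}$ both dominate $\Gamma_{\rm reg}$, and their traces are $P_T\leq1$ and $1$. It follows that $1-P_T\leq\epsilon(z)$ and $\|\Gamma_{\rm good}-\Gamma_{\rm all}\|_\Lo\leq2\epsilon(z)$. Together with \eqref{eq:step1} this gives
\begin{equation}
\label{eq:step2}
\|\EE_W\tr_E\rho(\Psi_T)-\Gamma_{\rm all}\|_\Lo\leq4\big(T\epsilon(z)\big)^{\frac12}.
\end{equation}

\smallskip\noindent
\emph{Step 3: averaging over $z$.} The operator $\Gamma_{\rm all}$ is the tensor product of the density matrices $\sum_{\by^j}\tr_E\rho(\Xi_{z^j,\by^j})$. By Lemmas \ref{l:chain} and \ref{l:couple} and by \eqref{eq:lip}, its average over $z$ is within $CTN^{-\frac14}$ of $\Gamma_\nu^{\otimes J}$.

Taking traces in Lemma \ref{l:chain} shows that, up to $CTN^{-\frac14}$, the average of $\epsilon(z)$ is the probability that $J$ independent lattice chains are not regular. We couple these chains with independent noisy orbits $\bq^j$ by Lemma \ref{l:couple}. Note that $(\ell+1)/N\leq r^2/2$. So if the couplings succeed, $\by$ is regular provided that
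\begin{itemize}
\item all the noise variables satisfy $|\eta_i^j|\leq r$;
\item all the $q_i^j$ are at distance at least $r^2$ from the boundaries of the cubes;
\item the $q_i^j$ are at mutual distances greater than $(2C_0+1)r$.
\end{itemize}
By \eqref{eq:nu} the first condition fails with probability at most $CT\ell^{-2}r^{-2}\leq CTr$. The second fails with probability at most $CTr$, since each $q_i^j$ is uniform. The third fails with probability at most $CT^2r$: we use Lemma \ref{l:rec} for points on the same orbit, and independence for points on different orbits. Hence the average of $\epsilon(z)$ is at most $CT^2r$. Averaging \eqref{eq:step2} completes the proof.
\end{proof}

\section{Agreement of the quantum and classical environments}
\label{s:agree}

The general result says that a probe cannot distinguish the quantum map from the deterministic classical one. We define the classical analogue of \eqref{eq:Gq} by
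\[
\Gc(V):=\int_{\TT^{2d}}A(\bq)\,dq_{-1}dq_0,\qquad\bq\text{ given by \eqref{eq:kappa}}.
\]

\begin{theo}
\label{t:4}
For every $K$ there is $C$ such that the following holds for all $N\geq C$ and for any probe of length $T\leq N^{6\delta}$. If $\|B\|\leq1$, then
\[
\PP\big(V\in\VV_K:\ |\tr B(\Gq(V)-\Gc(V))|>2N^{-10\delta}\big)\leq CN^{-10\delta}.
\]
If $\dim\HH\leq N^\delta$, then
\begin{equation}
\label{eq:t4}
\PP\big(V\in\VV_K:\ \|\Gq(V)-\Gc(V)\|_\Lo>N^{-20\delta}\big)\leq\exp(-N^{20\delta}).
\end{equation}
\end{theo}

\begin{proof}[Proof of Theorem \ref{t:3} assuming Theorem \ref{t:4}]
Put $E_i(k):=U_V^{-i}e(\langle k,q\rangle)U_V^i$. Given $k_i\in\ZZ^d$ with $|k_i|\leq2N^{\frac14}$, consider the probe
\[
\HH=\mathbb C^2,\qquad S_i(q)=\begin{pmatrix}e(\langle k_i,q\rangle)&0\\0&1\end{pmatrix},\qquad A=\frac12\begin{pmatrix}1&1\\1&1\end{pmatrix}.
\]
The upper right entries of $2\Gq$ and $2\Gc$ are
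\begin{equation}
\label{eq:char}
N^{-d}\tr E_{T-1}(k_{T-1})\cdots E_0(k_0)\qquad\text{and}\qquad\int e\Big(\sum_i\langle k_i,q_i\rangle\Big)dq_{-1}dq_0 .
\end{equation}
There are at most $N^C$ such probes with no more than four non-zero $k_i$'s. We apply \eqref{eq:t4} and the Borel--Cantelli lemma for each $K\in\NN$. For almost every $V\in\VV$ and all large $N$, the two quantities in \eqref{eq:char} then differ by at most $2N^{-20\delta}$ for all these probes.

Since $E_{-1}(k)u(q)=u(q-k/N)$, the quantization of $e(\langle k,q_{-1}\rangle+\langle l,q_0\rangle)$ is
\[
e(-\langle k,l\rangle/2N)\,E_0(l)E_{-1}(k).
\]
For $|k|,|l|\leq N^{\frac14}$ the scalar factor is $1+\mathcal O(N^{-\frac12})$. If $a$ and $b$ are two such characters, then up to these factors the operator in \eqref{eq:t3} is $E_m(l')E_{m-1}(k')E_0(l)E_{-1}(k)$. After a shift of time by one, this has the form appearing in \eqref{eq:char}. So for these characters the left hand side of \eqref{eq:t3} is at most $CN^{-20\delta}$. For any other pair of characters it is at most $2$. We now sum the Fourier series of $a$ and $b$, using $\sum(1+|k|+|l|)|\hat b(k,l)|\leq C\|b\|_{C^{2d+2}}$. This gives \eqref{eq:t3} with $C(N^{-20\delta}+N^{-\frac14})$ in place of $N^{-\delta}$.
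\end{proof}

Theorem \ref{t:4} follows from the next proposition, which we will use again in \S\ref{s:lind}.

\begin{prop}
\label{p:conc}
Let $V\in\VV_K^+$, and let $\Gamma$ be either $\Gq(V+W)$ or $\Gc(V+W)$. If $\|B\|\leq1$, then
\begin{equation}
\label{eq:conc1}
\PP_W\big(|\tr B(\Gamma-\Gamma_\nu)|>N^{-10\delta}\big)\leq3N^{-20\delta}.
\end{equation}
If $\dim\HH\leq N^\delta$, then
\begin{equation}
\label{eq:conc2}
\PP_W\big(\|\Gamma-\Gamma_\nu\|_\Lo>N^{-25\delta}\big)\leq\exp(-N^{25\delta}).
\end{equation}
\end{prop}

\begin{proof}
The trace norm of a matrix is at most the sum of the absolute values of its entries. Hence for $\Gc$ both estimates follow from Lemma \ref{l:class} applied to $F=\tr BA(\bq)$, with $B$ running over matrix units in the case of \eqref{eq:conc2}.

For $\Gamma=\Gq(V+W)$, the two cases of Proposition \ref{p:main} give
\[
\EE_W|\tr B(\Gamma-\Gamma_\nu)|^2=\tr\big((B\otimes B^*)\,\EE_W(\Gamma-\Gamma_\nu)^{\otimes2}\big)\leq3N^{-40\delta},
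\]
and \eqref{eq:conc1} is Chebyshev's inequality.

Suppose now that $\dim\HH\leq N^\delta$. Changing $(\theta_c,\eta_c)$ changes $U_{V+W}S_m$ by an operator of norm at most $2$ and of rank at most $C(Nr)^dN^\delta$. By \eqref{eq:Gq}, each entry of $\Gamma$ then changes by at most $\Delta=CTr^dN^\delta$, and $\Delta^2r^{-d}\leq CN^{-86\delta}$. We apply \eqref{eq:mcd} with $a=N^{-30\delta}$ to the real and imaginary parts of the entries. This gives $\|\Gamma-\EE_W\Gamma\|_\Lo\leq2N^{-28\delta}$, except with probability $4N^{2\delta}\exp(-N^{26\delta}/C)$. Proposition \ref{p:main} with $J=1$ then gives \eqref{eq:conc2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:4}]
Let $\mathscr B$ be either of the two sets in the statement. By Proposition \ref{p:conc} and the triangle inequality, the hypothesis of Lemma \ref{l:transfer} holds with $\epsilon=6N^{-20\delta}$ in the first case, and with $\epsilon=2\exp(-N^{25\delta})$ in the second. That lemma gives the stated bounds.
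\end{proof}

\section{Derivation of the Lindblad equation}
\label{s:lind}

We return to $d=1$ and treat Theorems \ref{t:1} and \ref{t:2} together. In the notation of \eqref{eq:Gq}, the state \eqref{eq:AN} is $A_N(T\tau)=\Gq(V)$, with
\begin{equation}
\label{eq:S}
S_m(q)=e^{-i\tau H}e^{-i\sqrt\tau\langle f(q),L\rangle}.
\end{equation}
The condition $T\tau\leq N^\delta$ is the same as $T\leq N^{6\delta}$. The bound \eqref{eq:probe} is immediate when $\|L_j\|\leq1$, and for \eqref{eq:semi} it is proved in Lemma \ref{l:probe}. It remains to compare $\Gamma_\nu$ with the Lindblad evolution.

Let $D$ be a matrix with $0\leq D\leq C$. In the case of \eqref{eq:semi} we also assume that $D\geq1/C$. On trace class operators we define
\begin{gather*}
\mathcal U_tB:=e^{-itH}Be^{itH},\qquad\mathcal T_vB:=e^{-i\langle v,L\rangle}Be^{i\langle v,L\rangle},\\
\dd_jB:=-i[L_j,B],\qquad\mathcal D:=\tfrac12\sum_{j,k}D_{jk}\dd_j\dd_k .
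\end{gather*}
For a word $w=(j_1,\dots,j_k)$ of length $|w|=k$ we put $\dd^w:=\dd_{j_1}\cdots\dd_{j_k}$, and we let $|B|_k:=\max_{|w|\leq k}\|\dd^wB\|_\Lo$. It is convenient to work with the Trotter approximations
\[
\mathcal E:=\mathcal U_\sigma e^{\sigma\mathcal D},\qquad\sigma:=\tau/R,\quad R\in\NN,
\]
which are contractions of $\Lo$. We need the following properties, with constants independent of $R$:
\begin{equation}
\label{eq:smooth}
\begin{gathered}
\|[\dd^w,\mathcal U_t]B\|_\Lo\leq Ct|B|_{|w|},\qquad 0\leq t\leq1,\quad|w|\leq4,\\
\sup_{i\geq0}|\mathcal E^iA|_4\leq C,\qquad\lim_{R\to\infty}\mathcal E^{mR}A=e^{m\tau\mathcal L_D}A .
\end{gathered}
\end{equation}
They are clear when $\|H\|,\|L_j\|\leq1$. For \eqref{eq:semi} and \eqref{eq:coh} they are proved in Appendix \ref{a:app}.

In what follows $f_j$ is regarded as a function of the second variable on $\TT^2$. With $\mathcal P$ given by \eqref{eq:P}, we define
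\begin{gather*}
u_j:=\sum_{m\geq1}\mathcal P^mf_j,\qquad D^\nu_{jk}:=\int(2f_ju_k+f_jf_k),\\
u_{jk}:=\sum_{m\geq1}\mathcal P^m\big(f_ju_k+\tfrac12f_jf_k-\tfrac12D^\nu_{jk}\big).
\end{gather*}
By Lemma \ref{l:gap} these series converge, $u_j$ and $u_{jk}$ have mean zero, and their $L^2$ norms are at most $C\log^4N$. They serve as correctors, as in the method of Papanicolaou--Stroock--Varadhan \cite{psv}.

\begin{prop}
\label{p:hom}
For the probe \eqref{eq:S} and $t=T\tau$,
\[
\|\Gamma_\nu-e^{t\mathcal L_D}A\|_\Lo\leq C(1+t)\sqrt\tau\log^4N+Ct\|D^\nu-D\| .
\]
\end{prop}

\begin{proof}
Put $B_m:=\mathcal E^{mR}A$. We first claim that, in $\Lo$,
\begin{equation}
\label{eq:onestep}
\dd^wB_{m+1}=\mathcal U_\tau\dd^wB_m+\mathcal O(\tau)\ \text{ for }|w|\leq2,\qquad B_{m+1}=\mathcal U_\tau(B_m+\tau\mathcal DB_m)+\mathcal O(\tau^2).
\end{equation}
To see this let $Y_i:=\mathcal E^iB_m$, $0\leq i\leq R$. For $|w|\leq2$, \eqref{eq:smooth} gives $\dd^wY_{i+1}=\mathcal U_\sigma\dd^wY_i+\mathcal O(\sigma)$. Hence $\dd^wY_i=\mathcal U_{i\sigma}\dd^wB_m+\mathcal O(\tau)$, which contains the first claim. It also shows that
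\[
Y_{i+1}=\mathcal U_\sigma(Y_i+\sigma\mathcal DY_i)+\mathcal O(\sigma^2)=\mathcal U_\sigma Y_i+\sigma\,\mathcal U_{(i+1)\sigma}\mathcal DB_m+\mathcal O(\sigma\tau).
\]
Iterating this $R$ times gives the second claim.

Let $F_m(z)$ be the conditional expectation of the state of the probe after $m$ steps of the noisy orbit, given $(q_{m-1},q_m)=z$. By the Markov property,
\[
F_0=A,\qquad F_{m+1}=\mathcal QF_m:=\mathcal P\big(\mathcal U_\tau\mathcal T_{\sqrt\tau f}F_m\big),\qquad\Gamma_\nu=\int F_T(z)\,dz .
\]
The operator $\mathcal Q$ is a contraction of $L^1(\TT^2;\Lo)$. Summing over repeated indices, we consider the approximate solution
\[
\widetilde F_m:=B_m+\sqrt\tau\,u_j\dd_jB_m+\tau\,u_{jk}\dd_j\dd_kB_m .
\]
Since $|B_m|_3\leq C$, Taylor's formula for $\mathcal T_{\sqrt\tau f}$ gives
\[
\mathcal T_{\sqrt\tau f}\widetilde F_m=B_m+\sqrt\tau(u_j+f_j)\dd_jB_m+\tau\big(u_{jk}+f_ju_k+\tfrac12f_jf_k\big)\dd_j\dd_kB_m+\mathcal O(\tau^{\frac32}\log^4N)
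\]
in $L^1(\TT^2;\Lo)$. By the definition of the correctors,
\[
\mathcal P(u_j+f_j)=u_j,\qquad\mathcal P\big(u_{jk}+f_ju_k+\tfrac12f_jf_k\big)=u_{jk}+\tfrac12D^\nu_{jk}.
\]
Together with \eqref{eq:onestep} this shows that
\[
\|\mathcal Q\widetilde F_m-\widetilde F_{m+1}\|\leq C\tau^{\frac32}\log^4N+C\tau\|D^\nu-D\| .
\]
We also have $\|\widetilde F_0-F_0\|\leq C\sqrt\tau\log^4N$ and $\int\widetilde F_T\,dz=B_T$. Summing the errors and letting $R\to\infty$ proves the proposition.
\end{proof}

Next we identify $D^\nu$. The law of the orbits of \eqref{eq:kappa} is invariant under $m\mapsto-m$. Hence both $D^\nu_{jk}$ and $(D_{V+W})_{jk}$ are given by
\[
\EE f_j(q_0)f_k(q_0)+2\sum_{m\geq1}\EE f_j(q_m)f_k(q_0),
\]
evaluated on the noisy orbit and on the orbits of $\kappa_{V+W}$, respectively. We compare the terms with $m\leq\log^4N$ using Lemma \ref{l:class}. If $V+W\in\VV_K$, the remaining terms contribute $\mathcal O(N^{-1})$, by Lemma \ref{l:gap} and \eqref{eq:mix}. So outside an event of $\PP_W$-probability at most $\exp(-N^{25\delta})$, which does not depend on the probe, $V+W\in\VV_K$ implies $\|D^\nu-D_{V+W}\|\leq N^{-20\delta}$.

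By Lemma \ref{l:GK} we can take $D=D_{V+W}$ in Proposition \ref{p:hom}. Outside the same event we obtain, for all $t=T\tau\leq N^\delta$,
\begin{equation}
\label{eq:final}
V+W\in\VV_K\ \Longrightarrow\ \|\Gamma_\nu-\exp(t\mathcal L_{D_{V+W}})A\|_\Lo\leq CN^{-\frac32\delta}\log^4N\leq\tfrac12N^{-\delta}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:2}]
We may assume that $N$ is large and that $\|B\|=1$. Let $\mathscr B$ be the set of potentials in $\VV_K$ for which \eqref{eq:t2} fails. We combine \eqref{eq:final} with \eqref{eq:conc1}, applied for each $T\leq N^{6\delta}$. This gives $\PP_W(V+W\in\mathscr B)\leq CN^{-14\delta}$ for all $V\in\VV_K^+$. By Lemma \ref{l:transfer}, $\PP(\mathscr B)\leq CN^{-7\delta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
Let $\mathscr B_N$ be the set of potentials in $\VV_K$ for which \eqref{eq:t1} fails for some admissible $(H,L_1,\dots,L_{2n},A)$. In each dimension up to $N^\delta$ we choose a $1/N$-net of such data, using the operator norm for $H$ and $L_j$ and the trace norm for $A$. Altogether these nets have at most $\exp(CN^{2\delta}\log N)$ points. Passing to a nearby point of a net changes $A_N(t)$ and $e^{t\mathcal L}A$ by at most $CN^{6\delta-1}$.

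We combine \eqref{eq:final} with \eqref{eq:conc2}, applied for each point of the nets and each $T\leq N^{6\delta}$. This gives $\PP_W(V+W\in\mathscr B_N)\leq\exp(-N^{20\delta})$ for all $V\in\VV_K^+$. By Lemma \ref{l:transfer}, $\sum_N\PP(\mathscr B_N)<\infty$. The Borel--Cantelli lemma, applied for each $K\in\NN$, completes the proof.
\end{proof}

\appendix

\section{Trace class estimates for semiclassical systems}
\label{a:app}

Here we prove \eqref{eq:smooth} and \eqref{eq:probe} under the assumptions of Theorem \ref{t:2}. Trace norm estimates for Lindblad evolution based on symbol calculus can be found in \cite{li}. For the class \eqref{eq:semi} a direct argument is available.

The maps $\mathcal T_v$ are phase space translations by vectors of length comparable to $(\gamma h)^{\frac12}|v|$. They form a strongly continuous action of $\RR^{2n}$ on $\Lo$ by isometries, with commuting generators $\dd_j$. We denote by $X_k$ the space of $C^k$ vectors of this action, with the norm $|\bullet|_k$. We have $e^{\sigma\mathcal D}=\EE\,\mathcal T_v$, where $v$ is a centred Gaussian vector with covariance $\sigma D$. In particular $e^{\sigma\mathcal D}$ commutes with the $\dd_j$. By translation and rescaling, $\|\dd^w\rho(\psi_z)\|_\Lo=C_w\gamma^{|w|/2}$. Hence $|A|_4\leq C$ for the states \eqref{eq:coh}.

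\begin{lemm}
\label{l:comm}
For $k\leq4$ the group $\mathcal U_t$ preserves $X_k$. If $0\leq t\leq1$ and $|w|\leq4$, then $\|[\dd^w,\mathcal U_t]B\|_\Lo\leq Ct|B|_{|w|}$.
\end{lemm}

\begin{proof}
Let $\mathcal U_t^0$ be the group corresponding to $p_2$. By the exact Egorov theorem, $\dd_j\mathcal U_t^0=\mathcal U_t^0\sum_ia_{ji}(t)\dd_i$ with a matrix $a(t)=I+\mathcal O(t)$ independent of $h$ and $\gamma$. So the lemma holds for $\mathcal U_t^0$.

We write $\mathcal U_t=\mathcal U_t^0\mathcal W_t$. Then $\mathcal W_t$ is an isometry of $\Lo$ and $\partial_t\mathcal W_t=\mathcal B_t\mathcal W_t$, where
\[
\mathcal B_tB:=-\frac ih\int[e^{i\langle k,Z\rangle},B]\,d\mu_t(k)
\]
and $\mu_t$ is the image of $\mu$ under a linear map which is bounded for $t\leq1$. We have $\dd_je^{i\langle k,Z\rangle}=\lambda_j(k)e^{i\langle k,Z\rangle}$ with $|\lambda_j(k)|\leq(\gamma h)^{\frac12}|k|$. Hence $\mathcal B_t$ is bounded on $X_0,\dots,X_4$ for each fixed $h$, and $\mathcal W_t$ preserves these spaces. Conjugation by $e^{i\langle k,Z\rangle}$ is $\mathcal T_v$ with $v=-(h/\gamma)^{\frac12}k$, so
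\[
\|[e^{i\langle k,Z\rangle},B]\|_\Lo\leq C(h/\gamma)^{\frac12}|k|\,|B|_1 .
\]
In each term of the Leibniz expansion of $[\dd^w,\mathcal B_t]B$ at least one derivative falls on $e^{i\langle k,Z\rangle}$. Since $\gamma h\leq1$, we obtain
\[
\|[\dd^w,\mathcal B_t]B\|_\Lo\leq Ch^{-1}(\gamma h)^{\frac12}(h/\gamma)^{\frac12}|B|_{|w|}=C|B|_{|w|}.
\]
By Duhamel's formula, $\|[\dd^w,\mathcal W_t]B\|_\Lo\leq C\int_0^t|\mathcal W_{t'}B|_{|w|}\,dt'$. Gr\"onwall's inequality bounds the right hand side by $Ct|B|_{|w|}$.
\end{proof}

Diffusion prevents these derivatives from growing in time. This is a trace class analogue of the estimate for the Fokker--Planck evolution in \cite[\S5]{gz}.

\begin{lemm}
\label{l:smooth}
If $1/C\leq D\leq C$ and $\sigma$ is small, then $\sup_{i\geq0}|\mathcal E^iB|_4\leq C|B|_4$.
\end{lemm}

\begin{proof}
Let $t=m\sigma\leq1$ and $k,|w|\leq4$. Lemma \ref{l:comm} gives
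\begin{equation}
\label{eq:short}
|\mathcal E^iB|_k\leq C|B|_k,\qquad\|[\dd^w,\mathcal E^i]B\|_\Lo\leq Ct|B|_{|w|},\qquad 0\leq i\leq m .
\end{equation}
Let $v_1,\dots,v_m$ be independent centred Gaussian vectors with covariance $\sigma D$, and let $e_j$ be the $j$th basis vector. For $B\in X_1$,
\[
\sum_{i=0}^{m-1}\mathcal E^{m-i}\dd_j\mathcal E^iB=\partial_\lambda\big|_{\lambda=0}\,\EE\,\mathcal U_\sigma\mathcal T_{v_m+\lambda e_j}\cdots\mathcal U_\sigma\mathcal T_{v_1+\lambda e_j}B .
\]
As in Bismut's formula, we move the derivative to the Gaussian density. This bounds the trace norm of the right hand side by
\[
\sigma^{-1}\,\EE\Big|\sum_i\langle D^{-1}v_i,e_j\rangle\Big|\,\|B\|_\Lo\leq Cm\,t^{-\frac12}\|B\|_\Lo .
\]
Now let $B\in X_k$ and $|w|\leq k-1$. By \eqref{eq:short}, $\dd_j\dd^w\mathcal E^mB=\mathcal E^{m-i}\dd_j\mathcal E^i\dd^wB+\mathcal O(t|B|_k)$ for each $i<m$. Averaging over $i$ gives
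\[
|\mathcal E^mB|_k\leq Ct|B|_k+Ct^{-\frac12}|B|_{k-1},\qquad1\leq k\leq4 .
\]
We choose $m$ so that $\frac14\leq Ct\leq\frac12$. Since $\mathcal E$ is a contraction of $X_0$, the lemma follows by iterating this inequality and by induction on $k$, with \eqref{eq:short} covering the intermediate times.
\end{proof}

The last statement in \eqref{eq:smooth} is Trotter's product formula. To see that it applies, note that operators with Schwartz kernels are dense in $\Lo$. When $\mu=0$ they are preserved by the explicit Gaussian semigroup, and hence they form a core for its generator. The term containing $\mu$ is a bounded perturbation, so they form a core for $\mathcal L_D$ as well.

\begin{lemm}
\label{l:probe}
Under the assumptions of Theorem \ref{t:2}, the operators \eqref{eq:S} satisfy \eqref{eq:probe} for $T\leq N^{6\delta}$.
\end{lemm}

\begin{proof}
It suffices to consider $A=\rho(\psi_z)$. Put $u:=S_{m-1}(q_{m-1})\cdots S_0(q_0)\psi_z$ and $t:=m\tau\leq N^\delta$. Between kicks, the Heisenberg equation for $Z$ is the linear Hamilton equation for $p_2$, with an added operator of norm at most $C\int|k|\,d|\mu|$. Each kick shifts $Z$ by $\mathcal O(\sqrt{h\tau})$. The flow of $p_2$ has norm at most $C(1+t)$, because $p_2$ is conserved and $|\nabla p_2|^2\leq Cp_2$. Hence
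\[
\|Z_ju\|\leq C(1+t)^2\big(1+\sqrt{h/\tau}\big).
\]
By Duhamel's formula,
\[
\|(e^{-i\langle v,L\rangle}-e^{-i\langle v',L\rangle})u\|\leq\sup_{0\leq\lambda\leq1}\|\langle v-v',L\rangle e^{-i\lambda\langle v',L\rangle}u\| .
\]
We take $v=\sqrt\tau f(q)$ and $v'=\sqrt\tau f(q')$. The Lipschitz constant in \eqref{eq:probe} is then at most
\[
C(1+t)^2\big(\sqrt{\tau/h}+1\big)\leq CN^{2\delta}\big(N^{\frac12-\frac52\delta}+1\big)\leq N^{\frac12}.\qedhere
\]
\end{proof}

\end{document}
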